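\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\kk}{{\mathbb{C}}}\nc{\PP}{{\mathbb{P}}}\nc{\QQ}{{\mathbb{Q}}}\nc{\ZZ}{{\mathbb{Z}}}
\nc{\CB}{{\mathcal{B}}}\nc{\CC}{{\mathcal{C}}}\nc{\CE}{{\mathcal{E}}}\nc{\CG}{{\mathcal{G}}}
\nc{\CJ}{{\mathcal{J}}}\nc{\CK}{{\mathcal{K}}}\nc{\CL}{{\mathcal{L}}}\nc{\CN}{{\mathcal{N}}}
\nc{\CO}{{\mathcal{O}}}\nc{\CQ}{{\mathcal{Q}}}\nc{\CS}{{\mathcal{S}}}\nc{\CT}{{\mathcal{T}}}
\nc{\CU}{{\mathcal{U}}}\nc{\CV}{{\mathcal{V}}}
\nc{\BD}{{\mathbf{D}}}\nc{\fM}{{\mathfrak{M}}}\nc{\fN}{{\mathfrak{N}}}\nc{\bD}{{\bar{D}}}
\nc{\RHom}{\operatorname{\mathsf{RHom}}}\nc{\Hom}{\operatorname{\mathsf{Hom}}}
\nc{\Ext}{\operatorname{\mathsf{Ext}}}\nc{\Ker}{\operatorname{\mathsf{Ker}}}
\nc{\Cone}{\operatorname{\mathsf{Cone}}}\nc{\Pic}{\operatorname{\mathsf{Pic}}}
\nc{\Gr}{{\mathsf{Gr}}}\nc{\Bl}{{\mathsf{Bl}}}\nc{\ch}{{\mathsf{ch}}}\nc{\pr}{{\mathsf{pr}}}

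\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[K\"uchle fourfolds and hyper-K\"ahler fourfolds]{On conics on K\"uchle fourfolds of type (c5) and hyper-K\"ahler fourfolds of square 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We associate with a general K\"uchle fourfold $X$ of type (c5) a hyper-K\"ahler fourfold of K3$^{[2]}$-type with a polarization of square 4. Its primitive cohomology is the vanishing cohomology of $X$, and the Hilbert scheme of conics on $X$ resolves a divisor in the class of the polarization.
\end{abstract}

\maketitle

\section{Introduction}

Three of the Fano fourfolds found by K\"uchle in~\cite{Ku} have middle cohomology of K3 type. Kuznetsov showed in~\cite{K15} that two of them are blowups of familiar varieties. The remaining one is
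\begin{description}
\item[(c5)] the zero locus $X$ of a section of $\CQ^\vee(1)\oplus\Lambda^2\CU^\vee\oplus\CO(1)$ on $\Gr(3,7)$,
\end{description}
where $\CU$ and $\CQ$ are the tautological subbundle and quotient bundle. Kuznetsov asked whether $X$ behaves like a cubic fourfold with respect to derived categories, rationality, and hyper-K\"ahler manifolds built from curves. We treat the last of these problems.

For a cubic fourfold the hyper-K\"ahler manifold is the variety of lines~\cite{BD}. For a Gushel--Mukai fourfold it is a double EPW sextic~\cite{IM,DK}. For type (c5) no construction was known. The survey~\cite{Fa}, which also announces some Hodge-theoretic results on $X$, records the long-standing expectation that twisted cubics should lead to a fourfold of K3$^{[2]}$-type. The ambient fivefold was described in~\cite{K16}, and irrationality of a very general $X$ was recently proved in~\cite{BFGMP}.

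We show that the expected fourfold exists, and that it is governed by conics. Denote by $T\subset H^4(X,\ZZ)$ the vanishing cohomology, and by $a\colon T\to H^2(D,\ZZ)$ the Abel--Jacobi map of the Hilbert scheme $D$ of conics on $X$.

\begin{theorem}\label{main}
Let $X$ be a general K\"uchle fourfold of type {\rm(c5)}. Then $D$ is a smooth connected threefold, and there is a morphism $f\colon D\to M$ to a projective hyper-K\"ahler fourfold of {\rm K3}$^{[2]}$-type with the following properties.
\begin{enumerate}
\item The morphism $f$ contracts three curves $\PP^1$ and three surfaces $\PP^1\times\PP^1$ to six points, and is an embedding elsewhere.
\item Its image $\bD$ is an ample divisor whose class $L$ has Beauville--Bogomolov square $q(L)=4$.
\item We have $a=f^*\circ\bar a$, where $\bar a\colon T\to L^\perp\subset H^2(M,\ZZ)$ is an isomorphism of integral Hodge structures (up to a Tate twist) with $q(\bar a\alpha,\bar a\beta)=-\alpha\cdot\beta$.
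\item The complement $M\setminus\bD$ is an open subset of the moduli space of simple vector bundles of rank $6$ on $X$.
\end{enumerate}
\end{theorem}

For very general $X$ the fourfold $M$ has Picard number 1. So it is not a moduli space of sheaves on a K3 surface, a variety of lines (square 6), or a double EPW sextic (square 2). Fourfolds of square 4 were recently studied from the projective point of view in~\cite{PRRS}.

The proof goes as follows. As was done for lines on a cubic in~\cite{KM}, we project conics to the orthogonal of an exceptional collection. This maps $D$ onto a divisor with ample normal bundle in a 4-dimensional moduli space. The main difficulty is compactness. We complete a neighborhood of the divisor to a normal projective variety, and prove that it is smooth by comparing it with an affine moduli space of matrix factorizations. We do not use stability conditions or fullness of any exceptional collection.

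One natural question is not settled here.

\begin{question}
Does a general polarized fourfold of {\rm K3}$^{[2]}$-type and square $4$ arise from a K\"uchle fourfold?
\end{question}

\section{Conics}

\subsection{Notation}

Let $W=\kk^7$, $G=\Gr(3,W)$, and $\CV=\CQ^\vee(1)\oplus\CU(1)\oplus\CO(1)$. A section of $\CV$ is a triple of a 4-form $\lambda$, a 2-form $\mu$, and a 3-form $\nu$ on $W$. We take it general. Let $Z$ be the zero locus of $(\lambda,\mu)$ and $\iota\colon X\to Z$ the hyperplane section given by $\nu$. By~\cite{Ku,K16}, $Z$ is a smooth fivefold with $\Pic Z=\ZZ h$, $K_Z=-2h$, $h^5=66$, and $b_4(Z)=h^{2,2}(Z)=4$, while $h^{3,1}(X)=1$ and $h^{2,2}(X)=24$.

The lattice $T$ is the orthogonal of $H^4(Z)$ in $H^4(X,\ZZ)$. It has signature $(20,2)$. Its discriminant group has at most 4 generators, so its form is indivisible. The monodromy of hyperplane sections is absolutely irreducible on $T$, and infinite because the form is indefinite. Hence it is Zariski dense in the orthogonal group~\cite[4.4.1]{De}, and for very general $X$ the Hodge group of $T$ is $\mathsf{SO}(T)$.

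Let $w_0$ span the kernel of $\mu$. The locus $\{U\ni w_0\}$ in $Z$ is the flag threefold~\cite{K16}. It cuts on $X$ a smooth sextic del Pezzo surface $\Sigma$, and there is an exact sequence
\begin{equation}\label{sigma}
0\to\CU\xrightarrow{\ \mu\ }\CQ^\vee\xrightarrow{\ w_0\ }\CO_X\to\CO_\Sigma\to0,
\end{equation}
since the kernel of $w_0$ is locally free and agrees with $\CU$ off $\Sigma$.

We call an exceptional collection on $Z$ a \emph{block} if $\RHom(A(1),B)=0$ for all its members $A,B$. Restriction to $X$ is fully faithful on a block.

\begin{lemma}\label{bott}
The triple $(\CU,\CQ^\vee,\CO)$ is a block, with $\RHom(\CU,\CQ^\vee)=\kk\mu$, $\RHom(\CU,\CO)=W^\vee$, and $\RHom(\CQ^\vee,\CO)=W$.
\end{lemma}
\begin{proof}
We apply Bott's theorem to the Koszul resolution of $\CO_Z$. Its terms have $\rho$-shifted weights $(x|y)$ with
\[
x\in\{765,\,754,\,653,\,543\},\qquad y\in\{4321,\,5431,\,6532,\,7543,\,7654\}.
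\]
Tensoring by $\CU$ (resp.\ $\CU^\vee$) lowers (resp.\ raises) one entry of $x$ by 1, and tensoring by $\CO(-1)$ lowers all three. A weight contributes only if its seven entries are distinct. By inspection, nothing contributes for
\[
\CO(-1),\quad \CU,\quad \CU(-1),\quad \CU\otimes\CU,\quad \CU\otimes\CU(-1),\quad \CU\otimes\CU^\vee(-1).
\]
For $\CO$, $\CU^\vee$, and $\CU\otimes\CU^\vee$ only the term $\CO_G$ contributes. For $\CU^\vee\otimes\CU^\vee$ there is one more contribution, and the cohomology is $(W^\vee\otimes W^\vee)/\mu$ in degree 0. The tautological sequence and Serre duality give the rest.
\end{proof}

\subsection{The Hilbert scheme}

A \emph{conic} is a subscheme with Hilbert polynomial $2t+1$. For a flag $V_1\subset V_5\subset W$ put $G(V_1,V_5)=\{V_1\subset U\subset V_5\}\cong\Gr(2,4)$.

\begin{lemma}\label{conics}
The fourfold $X$ contains no planes, and $\dim X\cap G(V_1,V_5)\le1$ for all flags. Each conic $C\subset X$ equals $X\cap G(V_1,V_5)$ for a unique flag, and
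\[
H^\bullet(\CU|_C)=V_1,\qquad H^\bullet(\CQ^\vee|_C)=V_5^\perp.
\]
The scheme $D$ is smooth of dimension $3$, and monodromy permutes its components transitively. The normal bundle $N=N_{C/X}$ has $H^0(N(-1))=0$, and the spaces $\Ext^k(\CO_C,\CO_C)=H^0(\Lambda^kN)$ have dimensions $1,3,3,1$.
\end{lemma}
\begin{proof}
On $G(V_1,V_5)$ the bundle $\CV$ is the sum of $\CO(1)^{\oplus4}$ and the two dual spinor bundles. Sections on $G$ restrict surjectively to this quadric and to its linear sections below. Containing a quadric surface in some $G(V_1,V_5)$ imposes 24 conditions, and these surfaces depend on 22 parameters. Containing a plane imposes 19 conditions, and planes depend on at most 16 parameters. As $X$ is a linear section of $G$, the first claim follows, and the plane of $C$ does not lie in $G$.

Global generation gives $h^0(\CU^\vee|_C)=5$ and $h^0(\CQ|_C)=6$. Hence $h^0(\CQ^\vee|_C)\ge2$ and $h^0(\CU|_C)\ge1$. A strict inequality would put $C$ in a linear subspace of $G$. This gives the flag and the cohomology.

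Conics in $G$ whose plane is not in $G$ form a smooth irreducible family of dimension 23, and each imposes 20 conditions. So the incidence variety of conics and triples $(\lambda,\mu,\nu)$ is smooth and irreducible. It dominates the space of triples, because $\Sigma$ contains conics. This proves the claims about $D$, and $H^1(N)=0$ since $\chi(N)=3$.

The normal bundle of $G(V_1,V_5)$ in $G$ is filtered by trivial and dual spinor bundles, so its twist by $\CO(-1)$ has no sections on $C$. Thus a section of $N(-1)$ is tangent both to $X$ and to $G(V_1,V_5)$, and so is zero. Since $\det N\cong\CO_C$, duality gives $H^1(\Lambda^2N)=0$. The local-to-global spectral sequence finishes the proof.
\end{proof}

We call $V_1=\kk w$ the \emph{vertex} of $C$, and write $H$ for the pullback of the hyperplane class by the vertex map $D\to\PP(W)$. The fiber of this map over $w_0$ is the union $\Gamma$ of the three pencils of conics $\Gamma_1,\Gamma_2,\Gamma_3$ on $\Sigma$.

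Let $Z_w\subset Z$ be the zero scheme of $w\in H^0(\CQ)$. For $w\notin\kk w_0$ it lies in $\Gr(2,V_6/w)$, where $V_6$ is the $\mu$-orthogonal of $w$. The 3-form $\lambda(w,-,-,-)$ on $V_6/w$ is dual to a bivector $\beta_w$. The equations of $Z_w$ in $x\in\Lambda^2(V_6/w)$ are
\begin{equation}\label{zw}
\beta_w\wedge x=0,\qquad \lambda(w,v,x)=0\quad(v\notin V_6),\qquad \mu(x)=0.
\end{equation}
If $\beta_w$ has rank 4, the first equation defines a smooth hyperplane section of $G(V_1,V_5)$, where $V_5/w$ is the support of $\beta_w$.

\begin{lemma}\label{vertex}
The vertex map has finite fibers outside $\Gamma$. The locus in $D\setminus\Gamma$ where $\beta_w$ has rank less than $4$ is a divisor. Every component of its closure $\Delta$ has negative degree on $\Gamma_1+\Gamma_2+\Gamma_3$.
\end{lemma}
\begin{proof}
If $\beta_w$ has rank 4, then $w$ determines $C$. Vanishing of $\beta_w$ imposes $10>6$ conditions, so does not occur. Rank 2 imposes 3 conditions, and then the first equation in~\eqref{zw} defines a $\PP^6$. The other two and $\nu$ are independent on it, since dependence imposes 5 more conditions. So $Z_w\cap X$ is an intersection of quadrics in $\PP^3$. If it contained infinitely many conics, it would be a quadric surface, contradicting $H^0(N(-1))=0$.

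For $C\notin\Gamma$ the form $\lambda(w,-,-,-)$ vanishes on $V_5$. Thus $\beta_w$ has rank 4 exactly when the 2-form $\lambda(w,v,-,-)$ on $V_5/w$, for $v\in V_6\setminus V_5$, is nondegenerate. As $\mu$ identifies $W/V_6$ with $V_1^\vee$, the Pfaffian of this form is a section of a line bundle of class
\begin{equation}\label{pf}
3H-c_1(W/V_5).
\end{equation}
This class is negative on each $\Gamma_j$, where $w$ is constant and $V_5$ moves. For fixed $C$ and $\mu$ the 2-form is an arbitrary element of the 3-dimensional annihilator of the plane of $C$. There the Pfaffian is a quadratic form of the same rank as $C$. So it cuts out an irreducible hypersurface in the incidence variety. Monodromy therefore permutes the components of $\Delta$ transitively, and they all have the same degree on $\sum\Gamma_j$.
\end{proof}

\subsection{The Abel--Jacobi map}

The next formula is the analogue of the one for lines in~\cite{BD}.

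\begin{proposition}\label{aj}
For $\alpha,\beta\in T$ we have $\int_DH\,a(\alpha)\,a(\beta)=-4\,\alpha\cdot\beta$. The threefold $D$ is connected.
\end{proposition}
\begin{proof}
As in Lemma~\ref{conics}, the conics in $Z$ whose plane is not in $G$ form a smooth sixfold. Let $Y$ be its closure in the product of the Hilbert scheme and the flag variety. The spaces $H^0(\CO_C(1))$ form a rank 3 bundle $\CG$ on $Y$, and $D$ is the zero scheme of its section $\nu$.

Let $\CC_2\to Y$ be the flat family of ordered length 2 subschemes of conics, and $e\colon\CC_2\to\Bl_{\rm diag}(Z\times Z)$ the natural map. Sections of $\CO(1)$ on length 2 subschemes form a rank 2 bundle $\CJ$, whose section $\nu$ cuts out $\Bl_{\rm diag}(X\times X)$. Let $\CK$ be the kernel of the surjection $\CG\to e^*\CJ$. By multiplicativity of Euler classes, $e_*(H\cap[\CC_2|_D])$ is the restriction to $\Bl_{\rm diag}(X\times X)$ of the codimension 4 class $\gamma=e_*(H\,c_1(\CK))$. Write
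\[
\gamma=\gamma_0+j_*(c\,\zeta^3+\gamma_1\zeta^2+\gamma_2\zeta+\gamma_3).
\]
Here $\gamma_0$ comes from $Z\times Z$, the other $\gamma_k$ come from $Z$, and $j$ embeds the exceptional divisor $\PP(T_Z)$, with hyperplane class $\zeta$. After restriction and pushforward to $X\times X$ we get $\gamma_0$ plus $c$ times the diagonal. As $\gamma_0$ annihilates $T\otimes T$, the integral in question equals $c\,\alpha\cdot\beta$. Moreover, $-c$ is the degree of $\gamma$ on $\PP(T_zZ)$ for a general $z=[U]\in Z$.

For all but finitely many $w\in\PP(U)$ the bivector $\beta_w$ has rank 4 and $Z_w$ is a conic smooth at $z$. Indeed, fix $w\in U$. Bivectors of rank at most 2 have codimension 2 among those killed by $\Lambda^2(U/w)$. Pairs of dependent linear forms on the tangent space of a quadric threefold also have codimension 2. The condition $\mu(w,-)=0$ has codimension 4.

Consequently $-c$ is the degree of $\CK$ on the family of conics $Z_w$, with their tangent directions at $z$, over a general line in $\PP(U)$. On this line $\deg(W/V_5)=3$ by~\eqref{pf}, so $\deg(V_5/V_1)=-2$. We have exact sequences
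\begin{gather*}
0\to (W/V_5)\oplus\CO(1)\xrightarrow{(\lambda,\mu)}\Lambda^2(V_5/V_1)^\vee\otimes\CO(1)\to\CG\to0,\\
0\to T_zZ_w\to T_zZ\otimes\CO\xrightarrow{\ dw\ }(W/U)\otimes\CO(1)\to0.
\end{gather*}
They give $\deg\CG=12-4=8$ and $\deg\CJ=-\deg T_zZ_w=4$. Hence $c=-4$.

Suppose $D$ has $n$ components. Each contains the same number of curves $\Gamma_j$, so $n\mid3$. The integral over one component is a form on $T$ invariant under a finite index subgroup of the monodromy. It is thus a multiple of $\alpha\cdot\beta$, and by transitivity the coefficient is $-4/n$. This must be an integer, so $n=1$.
\end{proof}

\section{Three bundles of rank 2}

\subsection{Degenerate trivectors}

Let $\tau\in\Lambda^3W$ be dual to $\lambda$. The equation $\lambda=0$ on $G$ says that $\tau$ vanishes in $\Lambda^3(W/U)$. Recall~\cite{Gu} that the complement of the open orbit in $\Lambda^3W$ is a hypersurface of degree 7. The trivector
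\begin{equation}\label{example}
e_{123}+f_{123}+e_0\wedge(k_1e_1\wedge f_1+k_2e_2\wedge f_2+k_3e_3\wedge f_3)
\end{equation}
lies in the open orbit if all $k_i\ne0$, and in the dense orbit of the hypersurface if exactly one $k_i$ vanishes. Suppose $k_1=0$ and put $K=\langle e_2,e_3,f_2,f_3\rangle$. Direct contraction shows that the $\varphi\in\PP(W^\vee)$ for which $\tau(\varphi)$ has rank 2 form a smooth conic in $\PP(K^\perp)$. The supports $\Pi_\varphi$ of these bivectors form a ruling of a smooth quadric in $\PP(K)$.

Replacing $\lambda$ by $\lambda+t\mu\wedge\mu$ does not change $Z$. It adds to $\tau$ a trivector divisible by $w_0$. The septic equation has weight $\det^3$, hence degree at most 3 in $t$. In~\eqref{example}, with $\mu=\sum e_i^\vee\wedge f_i^\vee$, the replacement shifts all $k_i$ equally.

It follows that a general pencil contains three degenerate trivectors, each of them general in the hypersurface. Let $K_i\subset W$ and $\Phi_i\subset\PP(K_i^\perp)$, $i=1,2,3$, be the corresponding 4-spaces and conics. The example also shows that the $K_i$ are distinct, do not contain $w_0$, and together with $w_0$ span $W$.

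Let $S_\varphi\subset Z$ be the zero scheme of $\varphi\in H^0(\CU^\vee)$. Part (1) below is a degenerate version of~\cite[Theorem~3.1]{K15}.

\begin{lemma}\label{sphi}
\begin{enumerate}
\item For general $\varphi\in\Phi_i$ the scheme $S_\varphi$ is a divisor of bidegree $(1,1)$ in $\PP(\Pi_\varphi)\times Q^3$. On it $\CU\cong\CO(-1,0)\oplus\CS$, where $\CS$ is the spinor bundle, and $\CQ^\vee$ is filtered by $\CO$ and $\CU$.
\item For every $\varphi\in\Phi_i$ the scheme $S_\varphi\cap X$ is an irreducible, generically reduced surface.
\item For general $\varphi\in\Phi_i$ and $\varphi'\in\Phi_j$ with $i\ne j$, the scheme $S_\varphi\cap S_{\varphi'}$ is a line in a fiber over $\PP(\Pi_\varphi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V=\Ker\varphi$ and $\Pi=\Pi_\varphi$, and write $\tau=e\wedge\tau(\varphi)+\tau'$ with $\tau'\in\Lambda^3V$. Let $R$ be the scheme of $\mu$-isotropic $U\subset V$ for which $\Pi\to V/U$ drops rank. Then $S_\varphi$ is the hyperplane section of $R$ given by $\tau'$. If $\mu$ is nondegenerate on $V$ and on $\Pi$, then $V=\Pi\oplus\Pi'$ orthogonally, and $R$ consists of sums of a line in $\Pi$ and a Lagrangian plane in $\Pi'$. This proves (1).

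The pairs $(\tau,[\varphi])$ with $\tau(\varphi)$ of rank 2 form an irreducible variety of dimension 35, on which $\tau'$ is arbitrary. The septic has dimension 34. So for (2) we may discard subsets of codimension 2 in the space of all $(\tau,[\varphi],\mu,\nu)$. In particular we may assume $\mu(u,-)|_V\ne0$ for all $u\in\PP(\Pi)$. Let $V_u\subset V$ be the kernel of this form.

The pairs $(u,U)$ with $U\in R$ and $u\in U\cap\Pi$ form a fibration over $\PP(\Pi)$ in hyperplane sections of $G(u,V_u)$. It maps onto $R$, isomorphically where $\Pi\not\subset U$. So $R$ is an irreducible, generically reduced fourfold. By~\cite[Th\'eor\`eme~1.4]{Be}, the hyperplanes that fail to cut an irreducible, generically reduced divisor on an integral $n$-fold have codimension at least $n-1$. Applying this to $\tau'$ and $\nu$ gives (2).

For general $\varphi,\varphi'$ the form $\varphi'$ is nonzero on both $\Pi$ and $\Pi'$, as otherwise $K_i=K_j$. So it cuts out a line in a fiber of $\PP(\Pi)\times Q^3$. This line meets $S_\varphi$. It lies in $S_\varphi$, because two threefolds in $Z$ have no isolated intersection points.
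\end{proof}

Fix a general $\varphi\in\Phi_i$ and put $S=S_\varphi$. It is a local complete intersection of codimension 2 with $\det N_{S/Z}=\CO(1,0)$. So the kernel $E_i$ of $\varphi\colon\CU\to\CO$ is a rank 2 bundle with $E_i^\vee\cong E_i(1)$, and we have exact sequences
\begin{gather}
0\to E_i\to\CU\to\CO\to\CO_S\to0,\label{res}\\
0\to\CO\to\CU^\vee\to E_i^\vee\to\CO_S(1,0)\to0.\label{dual}
\end{gather}

\begin{proposition}\label{block}
The bundles $E_i$ are mutually orthogonal, and $(E_1,E_2,E_3,\CU,\CQ^\vee,\CO)$ is a block. Moreover, $\RHom(E_i,\CU)=\kk^2$, $\RHom(E_i,\CO)=\kk^8$, and $E_i^\vee$ is globally generated.
\end{proposition}
\begin{proof}
The resolution of $\CO_S$ on $\PP^1\times Q^3$ shows that $\CO(k,-1)$, $\CS(k,0)$, $\CS(k,-1)$, and $\CO(0,-2)$ are acyclic on $S$. It also gives $H^\bullet(S,\CU^\vee)=W^\vee/\varphi$ and $H^\bullet(S,\CQ)=W$. Now~\eqref{res} and Lemma~\ref{bott} give $\RHom(A,E_i)=\RHom(A(1),E_i)=0$ for $A=\CU,\CQ^\vee,\CO$.

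By~\eqref{res} and duality,
\begin{equation}\label{onS}
\RHom(E_i,P)=H^\bullet(S,P|_S(1,0))\qquad\text{for }P\in\langle\CU,\CO\rangle^\perp.
\end{equation}
The bundle $E_i|_S$ is filtered by $\CO(-1,0)$ and $\CO(0,-1)$. So~\eqref{onS} equals $\kk$ for $P=E_i$ and vanishes for $P=E_i(-1)$.

For $j\ne i$, the bundle $E_j|_S(1,0)$ is quasi-isomorphic to $\CU(1,0)\to\CO(1,0)\to\CO_\ell$, where $\ell$ is the line of Lemma~\ref{sphi}(3). On cohomology this gives the exact sequence $0\to\kk\to\kk^2\to\kk\to0$. After the twist by $\CO(-1,-1)$ all three terms are acyclic. The last assertions follow from~\eqref{dual}.
\end{proof}

\begin{proposition}\label{filtration}
The bundle $\CE=\bigoplus_i E_i^{\oplus2}$ on $Z$ has a filtration with factors $\CU^\vee(-1)$, $\Lambda^2\CQ^\vee$, and $\CU$.
\end{proposition}
\begin{proof}
Put $\Lambda=\Lambda^2\CQ^\vee$. For general $w$ the scheme $Z_w$ is a conic, resolved by the Koszul complex
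\begin{equation}\label{koszul}
\CO(-1)\to\CQ(-1)\to\Lambda\to\CQ^\vee\to\CO.
\end{equation}
With Lemma~\ref{bott} this gives $\RHom(\CO,\Lambda)=0$ and $\RHom(\CU,\Lambda)=(V_5^\perp/\mu(w))[-1]=\kk[-1]$. Let $\Lambda'$ be the nonsplit extension of $\CU$ by $\Lambda$. As $\Lambda^\vee\cong\Lambda(1)$, we have $\Ext^1(\Lambda,\CU^\vee(-1))=\kk$. As $\RHom(\CU,\CU^\vee(-1))=0$, this class lifts to an extension $\CE'$ of $\Lambda'$ by $\CU^\vee(-1)$.

By construction $\CE'\in\langle\CU,\CO\rangle^\perp$. On $S$ it is filtered by two copies each of $\CU$ and $\CU^\vee(-1)$. So~\eqref{onS} gives $\Hom(E_i,\CE')=\kk^2$.

We claim that $\CE'$ is slope semistable. The bundles $E_i,\CU,\CQ^\vee$ have $c_1=-h$ and their positive exterior powers have no sections, so they are stable. Hence $\Lambda$ is semistable. It is stable, because $(\Lambda^2\Lambda)(1)$ and $(\Lambda^4\Lambda)(2)$ are both the traceless part of $\CQ\otimes\CQ^\vee$, which has no sections.

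For a subsheaf $I\subset\CE'$ consider the additive quantity $2c_1+\mathrm{rank}$. It is at most $-1$ on nonzero subsheaves of $\CU^\vee(-1)$, at most $0$ on subsheaves of $\Lambda$, and at most $1$ on subsheaves of $\CU$. If it is positive on $I$, then in codimension 1 the graded pieces of $I$ are $(0,0,\CU)$ or $(0,\Lambda,\CU)$. In either case one of the two extensions splits, which is false.

So the kernel of the evaluation map $\CE\to\CE'$, if nonzero, has slope $-1/2$. It is then a direct summand of $\CE$, which is impossible. An injection of bundles with equal rank and determinant is an isomorphism.
\end{proof}

\begin{corollary}\label{lattice}
The classes $c_2(E_i)$ are linearly independent with sum $h^2$. The discriminant of $T$ divides $8$.
\end{corollary}
\begin{proof}
The filtration gives $\ch_2(\CE)=h^2$, hence $\sum c_2(E_i)=h^2$. By~\eqref{sigma}, $[\Sigma]=h^2-2c_2(\CU)$ and $\Sigma^2=\chi(\CO_\Sigma,\CO_\Sigma)=2$. By Proposition~\ref{block} and Riemann--Roch on $X$, the differences $c_2(E_i)-c_2(E_j)$ have square 2 and are orthogonal to $\Sigma$. They are orthogonal to $h^2$ too, since $\chi(E_i(k))$ does not depend on $i$ for $k=-1,0,1$. Thus
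\[
c_2(E_i)^2=8,\qquad c_2(E_i)\,c_2(E_j)=7,\qquad c_2(E_i)\cdot\Sigma=2.
\]
The Gram determinant of these four classes is 32. Replacing $\Sigma$ by $c_2(\CU)$ gives a lattice of discriminant 8 whose orthogonal is $T$.
\end{proof}

\subsection{Jumping conics}

For $\varphi\in\Phi_i$ and $u\in\PP(\Pi_\varphi)$ the scheme $X\cap G(u,V_u)$ is cut out by the three linear forms $\mu,\tau',\nu$, so it is a conic. This defines a section of the vertex map over the quadric in $\PP(K_i)$. Denote its image by $\Theta_i\cong\PP^1\times\PP^1$, and put $\Theta=\bigcup\Theta_i$. It is disjoint from $\Gamma$.

\begin{lemma}\label{jump}
We have $H^\bullet(E_i|_C)\ne0$ if and only if $C\in\Theta_i$. In this case there is an exact sequence $0\to\CO_{S'}\to\CL\to\CO_C\to0$, where $\CO_{S'}$ and $\CL$ have resolutions on $X$ of the form~\eqref{res} and~\eqref{dual}.
\end{lemma}
\begin{proof}
By stability, a nonzero $b\in\Hom(E_i,\CU)$ is injective, so it gives a nonzero $\varphi_b=\Lambda^2b\in W^\vee$. Since $E_i$ is rigid, infinitely many points of $\Phi_i$ arise in this way. Hence all $\varphi_b$ lie in $\Phi_i$. By Lemma~\ref{sphi}(2) and the Hilbert--Burch theorem, $S'=S_{\varphi_b}\cap X$ is an integral Cohen--Macaulay surface. The sheaves $\CO_{S'}$ and $\CL=\omega_{S'}(1)$ have the stated resolutions, and $h^0(\CL)=2$.

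We have $\chi(E_i|_C)=0$. Suppose $0\ne s\in H^0(E_i|_C)$. It vanishes nowhere, as $E_i^\vee$ is globally generated. For each $b$, either $b(s)$ spans $V_1$, or $b(s)=0$ and $\varphi_b$ vanishes on $C$. In both cases $\varphi_b(w)=0$. So $w\in K_i$, and in particular such conics form a divisor in $D$.

Since $h^0(\CU|_C)=1$, we can choose $b\ne0$ with $b(s)=0$. Then $s$ induces a surjection $\CL\to\CO_C$. Its kernel has a nonzero section, so contains $\CO_{S'}$. The Hilbert polynomials of $\CL$ and $\CO_{S'}$ differ by $2t+1$, as one sees for general $b$. So the kernel equals $\CO_{S'}$.

For general $b$ the zero loci of sections of $\CL$ belong to $\Theta_i$, and the remaining $b$ contribute only curves in $D$. So our divisor is supported in $\Theta_i$. Conversely, the subbundle $\CO(-1,0)\subset E_i|_S$ is trivial on the conics of $\Theta_i$ lying in $S$.
\end{proof}

Let $\pi\colon\CC\to D$ be the universal conic, and $\CN$ the line bundle on $D$ with fiber $H^0(\det N)$.

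\begin{lemma}\label{theta}
If $Z\cap G(V_1,V_5)\ne C$, then $C\in\Theta$. The class of $\det V_5^\perp\otimes\CN$ is numerically equivalent to $H$ plus a divisor supported on $\Theta$.
\end{lemma}
\begin{proof}
In the first case $Q=Z\cap G(V_1,V_5)$ is a quadric surface. On it $\CO(-1)$ and the spinor bundles of $G(V_1,V_5)$ are acyclic. So Proposition~\ref{filtration} gives $h^0(\CE|_Q)=2$ and $h^0(\CE|_Q(-1))=0$. Hence $H^0(\CE|_C)\ne0$.

Put $\delta=c_1(V_5^\perp)$ and $n=c_1(\CN)$. On $\CC$ we have $\CO(-1)\cong\omega_\pi\otimes\pi^*\CN^{-1}$. Therefore $c_1(R\pi_*)$ takes the values $n-H$, $n+2\delta$, and $-H$ on $\CU^\vee(-1)$, $\Lambda^2\CQ^\vee$, and $\CU$. Their sum $2(n+\delta-H)=c_1(R\pi_*\CE)$ is supported on $\Theta$.
\end{proof}

\section{The hyper-K\"ahler fourfold}

\subsection{Projections of conics}

By Proposition~\ref{block} and Serre duality, $(\CU,\CQ^\vee,\CO,E_1^\vee,E_2^\vee,E_3^\vee)$ is a block. Let $\CB\subset\BD(Z)$ be the subcategory it generates, and $\CT=\langle\CB(-1),\CB\rangle$. Let $\pr$ be the left mutation functor on $\BD(X)$ through $\iota^*\CB$, and put
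\[
F_C=\pr(\CO_C)[-2].
\]
By Lemma~\ref{jump}, $F_C\cong F_i:=\pr(E_i)[1]$ for all $C\in\Theta_i$. By~\eqref{sigma}, $F_C\cong\pr(\CO_\Sigma(-C))[-1]$ is constant along each $\Gamma_j$.

Call $F\in\BD(X)$ \emph{good} if $\iota_*F\in\CB(-1)$. This is an open condition, and $F_C$ is good exactly when $\CO_C\in\CT$. The next argument comes from~\cite{KM,K19}. Let $\epsilon\colon F\to F(-1)[2]$ be the connecting map of the triangle $F(-1)[1]\to\iota^*\iota_*F\to F$.

\begin{lemma}\label{serre}
If $F$ is good, the trace of $x\circ y\circ\epsilon$ is a perfect pairing between $\Ext^k(F,F)$ and $\Ext^{2-k}(F,F)$. The object $F_C$ is good if $C\in\Theta$ or $C\notin\Gamma\cup\Delta$.
\end{lemma}
\begin{proof}
For good $F$ we have $\RHom(\iota_*F(1),\iota_*F)=0$. So $\epsilon$ identifies $\Ext^k(F,F)$ with $\Ext^{k+2}(F,F(-1))$, and Serre duality applies.

By Proposition~\ref{filtration} the complex~\eqref{koszul} lies in $\CT$ for every $w$. If $C\notin\Gamma\cup\Delta\cup\Theta$, then $Z_w=C$ by Lemma~\ref{theta}, so this complex resolves $\CO_C$.

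For $\Theta_i$ it suffices to treat a general point $C$. It is not in $\Delta$, since all components of $\Delta$ meet $\Gamma$. So $Z_w$ is a quadric surface $Q$, a fiber of some $S\to\PP^1$. By~\eqref{res} and~\eqref{dual}, $\CO_Q\in\CT$. As $\det N_{Q/Z}$ is trivial, the cohomology sheaves of~\eqref{koszul} are $\CO_Q$ and $\CO_Q(-1)$. Hence $\CO_Q(-1)\in\CT$, and so $\CO_C\in\CT$.
\end{proof}

Let $\fM$ be the locally separated algebraic space of complexes on $X$ with only scalar endomorphisms and no negative self-extensions~\cite{In}.

\begin{proposition}\label{ext}
For each $C$ the spaces $\Ext^k(F_C,F_C)$ have dimensions $1,4,1$ for $k=0,1,2$ and vanish otherwise. The resulting morphism $f\colon D\to\fM$ is an immersion outside $\Gamma\cup\Theta$, with normal bundle $\det V_5^\perp\otimes\CN$. If $C\ne C'$ do not lie in the same $\Gamma_j$ or $\Theta_i$, then $\Hom(F_C,F_{C'})=0$ or $\Hom(F_{C'},F_C)=0$.
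\end{proposition}
\begin{proof}
Let $C\notin\Theta$. The mutations through $E_i^\vee$ do not change $\CO_C$. So $F=F_C$ is the sheaf in the exact sequence
\begin{equation}\label{fc}
0\to F\to P\to I_C\to0,\qquad P=(V_1\otimes\CQ^\vee\oplus V_5^\perp\otimes\CU)/(V_1\otimes\CU).
\end{equation}
The map to $I_C$ is onto because $C=X\cap G(V_1,V_5)$. By adjunction $\Ext^k(F,F)=\Ext^{k+2}(\CO_C,F)$. Using Lemma~\ref{conics} we find that these spaces vanish for $k>2$, and that there is an exact sequence
\begin{multline}\label{les}
0\to\kk\to\Hom(F,F)\to\Ext^2(\CO_C,P)\to H^0(N)\xrightarrow{df}\Ext^1(F,F)\\
\to\Ext^3(\CO_C,P)\xrightarrow{\ r\ }H^0(N^\vee)\otimes\CN\to\Ext^2(F,F)\to0.
\end{multline}
Up to the factor $\CN$, the complex $\RHom(\CO_C,P)$ is $V_1\otimes V_1\to(V_1\otimes V_5^\perp)^{\oplus2}$ in degrees 2 and 3, with differential given by $\mu$.

On each summand $r$ sends $w\otimes\varphi$, up to sign, to the restriction to $X$ of the section $w\otimes\varphi$ of $\Omega_G|_C=(\CU\otimes\CQ^\vee)|_C$. This restriction is injective since $H^0(\CV^\vee|_C)=0$. So $r$ has rank 2.

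If $C\notin\Gamma$, then $\Ext^2(\CO_C,P)=0$ and $\Ker r=V_1\otimes(V_5^\perp/\mu(V_1))\otimes\CN$. This gives the dimensions and the normal bundle. If $C\in\Gamma$, then $\Ext^2(\CO_C,P)=\kk$ and $\dim\Ker r=2$. The former injects into $H^0(N)$, because $F_C$ is constant along $\Gamma_j$. Again the dimensions are $1,4,1$.

Now consider $F_i$. On $X$ we have $\RHom(E_j^\vee,E_i)=\delta_{ij}\kk[-4]$. Let $R$ be the kernel of $\CO^{\oplus8}\to E_i^\vee$, and $P'\to R$ its projection to $\langle\CU,\CQ^\vee\rangle$. Then
\[
\Cone(E_i\to\pr(E_i))\cong\Cone(P'\to R)[-2].
\]
By~\eqref{sigma}, $P'$ is an extension of $\RHom(\CQ^\vee,R)\otimes I_\Sigma$ by $\RHom(\CU,R)\otimes\CU$, so it sits in degrees $\ge0$. The displayed cone thus sits in degrees $\ge1$. Hence $\Ext^k(F_j,F_i)=\Ext^k(E_j,E_i)$ for $k\le0$. Lemma~\ref{serre} and $\chi(F_i,F_i)=-2$ give the dimensions.

This also shows $\Hom(F_j,F_i)=0$ for $i\ne j$. For $C'\notin\Theta$ we have $\Hom(F_i,F_{C'})=\Hom(E_i[1],F_{C'})=0$. For $C'\notin\Theta\cup\Gamma$ the sheaf $P$ in~\eqref{fc} is locally free, so $\Hom(F_C,F_{C'})=\Hom(\CO_C,\CO_{C'})=0$.

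Finally, for $C\in\Gamma$ the sheaf $F_C$ is the kernel of a surjection $\CU^{\oplus2}\to\CO_\Sigma(-C)$. Let $C'$ lie in another pencil. A map $F_C\to F_{C'}$ extends to the double duals, and the induced map $\CO_\Sigma(-C)\to\CO_\Sigma(-C')$ is zero. So it comes from $\Hom(\CU^{\oplus2},F_{C'})=0$.
\end{proof}

\subsection{A compactification}

\begin{proposition}\label{compact}
The set $\bD=f(D)$ has a smooth Hausdorff neighborhood $M^\circ\subset\fM^{\rm an}$ of dimension $4$. It embeds as an open set in a normal projective variety $M$, in which $\bD$ is an ample divisor. Its class $L$ satisfies $f^*L\equiv H+\sum a_i\Theta_i$ with $a_i>0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{aj} the class of $\CC$ has a nonzero component in $H^3(\Omega^1_X)\otimes H^0(\Omega^2_D)$. So does $\ch_3$ of the family $F_C$, since mutations add only classes coming from $Z$. At a point of $D$ this component is proportional to the trace of the product of two Kodaira--Spencer classes with the Atiyah class of $F_C$ (see~\cite{KM}). So for general $C$ the semiregularity map $\kk=\Ext^2(F_C,F_C)\to H^3(\Omega_X^1)$ is injective.

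A semiregular sheaf has unobstructed deformations~\cite[\S7]{BF}. Thus $\fM$ has dimension 4 at a general point of $\bD$, and at least 4 at each of its points. By Proposition~\ref{ext} it is smooth along $\bD$. Two inseparable points of $\fM^{\rm an}$ have nonzero morphisms in both directions, by semicontinuity. So the closed set of inseparable pairs misses the compact set $\bD\times\bD$, and $\bD$ has a Hausdorff neighborhood.

By Proposition~\ref{ext} and Lemma~\ref{theta}, $f^*L\equiv H+\sum a_i\Theta_i$. The surfaces $\Theta_i$ are disjoint and contracted by $f$, and $H$ is ample on them, so $a_i>0$. Let $V$ be the strict transform of a subvariety of $\bD$ of dimension $k>0$. By Lemma~\ref{vertex}, $H^k\cdot V>0$. The case $k=1$ shows that $f^*L$ is nef. Then $(f^*L)^k\cdot V\ge H^k\cdot V>0$, and $L|_{\bD}$ is ample by the Nakai--Moishezon criterion.

Choose a positive metric on $\CO(\bD)$ near $\bD$. If $s$ is the equation of $\bD$, the function $-\log\|s\|^2$ is strictly plurisubharmonic, so a small neighborhood $M^\circ$ has strongly pseudoconcave boundary. Rossi's theorem~\cite{Ro,AS} says that in dimension at least 3 such a boundary can be filled by a normal Stein space. We obtain a compact normal $M\supset M^\circ$ with $M\setminus\bD$ Stein. Every positive-dimensional subvariety meets $\bD$, so $L$ is ample on $M$ by the same criterion.
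\end{proof}

As $\bD$ is ample and lies in the smooth locus, $M$ has finitely many singular points. We now show that there are none.

\subsection{Matrix factorizations}

From now on $X$ is very general. Let $\fN$ be the moduli space of sheaves $F$ on $X$ with a resolution
\begin{equation}\label{mf}
0\to\CO(-1)^{\oplus12}\xrightarrow{\ \phi\ }\CE\to\iota_*F\to0.
\end{equation}
By Proposition~\ref{block} the resolution is functorial, also in families, and its existence is an open condition. Such an $F$ is a good vector bundle of rank 6.

\begin{lemma}\label{affine}
The space $\fN$ is an affine open subscheme of $\fM$.
\end{lemma}
\begin{proof}
To give~\eqref{mf} is to give a pair $\phi\colon\CO(-1)^{\oplus12}\to\CE$, $\psi\colon\CE\to\CO^{\oplus12}$ with both compositions equal to $\nu$. These pairs form an affine scheme of quiver representations, acted on by $\mathsf{GL}_{12}\times\mathsf{GL}_2^3$. It suffices to show that all the representations are simple. Then the orbits are closed, the stabilizers are scalar, and $\fN$ is the affine quotient.

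A subrepresentation gives a vector bundle $F'$ of rank $r=\sum b_i$ on $X$, resolved by $\CO(-1)^{\oplus2r}\to\bigoplus E_i^{\oplus b_i}$. Grothendieck--Riemann--Roch, multiplied by $e^{h/2}$, reads
\[
\iota_*\bigl(\ch(F')(1+h^2/24+\dots)\bigr)=\sum b_i\,\ch(E_i)e^{h/2}-2re^{-h/2}.
\]
In degrees 2 and 3 it gives
\begin{equation}\label{grr}
\iota_*c_1(F')=-\sum b_i\,c_2(E_i),\qquad \iota_*\ch_2(F')=0.
\end{equation}
By Corollary~\ref{lattice} all $b_i$ equal one number $b$, and $c_1(F')=-bh$. The class $\ch_2(F')$ is a Hodge class in $T_\QQ$, so it is zero. If $b=1$, then $h^2=2c_2(F')$ and $66=4c_2(F')^2$, which is absurd. So $b=0$ or $b=2$.
\end{proof}

\begin{lemma}\label{near}
After shrinking $M^\circ$, the set $M^\circ\setminus\bD$ lies in $\fN$ outside an analytic subset of codimension at least $2$.
\end{lemma}
\begin{proof}
Let $C\notin\Gamma\cup\Delta\cup\Theta$. In~\eqref{fc} we have $P\cong\CQ^\vee\oplus\CU$, mapping to $I_C$ by $(w,\varphi)$, where $\varphi$ and $\mu(w)$ form a basis of $V_5^\perp$. For $A=\CU,\CQ^\vee,\CO$ the only nonzero groups $\Ext^k(F_C,A)$ are
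\[
\Hom(F_C,A)=\Hom(P,A)/\Hom(I_C,A),\qquad \Ext^1(F_C,A)=H^0(A|_C).
\]
Their dimensions are $1,2,13$ and $1,2,1$ respectively.

Let $\xi\in\Ext^1(F_C,F_C)$ be transverse to $\bD$. Its image in $\Ext^1(F_C,P)=H^0(P|_C)$ spans the kernel of $r$ in~\eqref{les}, so is proportional to $(\varphi,\pm w)$. Hence the product with $\xi$ is a surjection $\Hom(F_C,A)\to\Ext^1(F_C,A)$ in all three cases. Near $F_C$ the complex $\RHom(-,A)$ is given by a matrix vanishing along $\bD$, and we have just shown that its normal derivative is surjective. So a nearby sheaf $F\notin\bD$ has
\[
\RHom(F,\CU)=\RHom(F,\CQ^\vee)=0,\qquad\RHom(F,\CO)=\kk^{12}.
\]

This $F$ is good by Lemma~\ref{serre}. Since $\RHom(\iota_*F,A(-1))=\RHom(F,A)[-1]$, the sheaf $\iota_*F$ lies in $\langle\CO(-1),E_1,E_2,E_3\rangle$, with first component $\CO(-1)^{\oplus12}[1]$. The other component is an extension of sheaves, hence of the form $\bigoplus E_i^{\oplus b_i}$. By~\eqref{grr} all $b_i=2$, so $F\in\fN$.

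Suppose now that $M^\circ\setminus\fN$ has a divisorial component $B\ne\bD$ meeting $\bD$. Then $f^*B$ is supported in $\Delta\cup\Theta$ and contains a component of $\Delta$. By Lemma~\ref{vertex} its degree on $\sum\Gamma_j$ is negative. This is impossible, as $f$ contracts the $\Gamma_j$.
\end{proof}

\begin{proposition}\label{smooth}
The variety $M$ is smooth and holomorphic symplectic, and $M\setminus\bD$ is an open subset of $\fN$.
\end{proposition}
\begin{proof}
Let $\fN_0$ be the irreducible component of $\fN$ meeting $M^\circ$. It has dimension 4. By Lemma~\ref{serre} and $\chi(F,F)=-2$, the tangent spaces of $\fN$ along it are 4-dimensional. So $\fN_0$ is smooth.

Since $\fN_0$ is affine, Lemma~\ref{near} and the Riemann and Hartogs extension theorems give a holomorphic map $g\colon M\setminus\bD\to\fN_0$. Its ramification divisor misses $M^\circ$, so it is empty, $\bD$ being ample. Thus $g$ is \'etale outside finitely many normal points. By purity of the branch locus it is \'etale everywhere, and $M$ is smooth.

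The coordinates of $g$ are meromorphic along $\bD$, so $g$ is algebraic and one of them has a pole there. Hence there is an open subset of $M^\circ\cap\fN_0$ disjoint from the compact set $g(M\setminus M^\circ)$. A general point of it has only one preimage. So $g$ is birational, and therefore an open immersion.

The pairing of Lemma~\ref{serre} is a holomorphic bilinear form on the tangent bundle of $M^\circ$. It is skew, since the obstructions $x\circ x$ vanish, and it is nondegenerate outside codimension 2. It extends to $M$ by Hartogs' theorem. Its degeneracy divisor misses $M^\circ$, so it is empty.
\end{proof}

\subsection{The Beauville--Bogomolov form}

A curve in $\Gamma$ or $\Theta$ parameterizes conics sweeping out the intersection of $X$ with a 3-cycle on $Z$. So the classes $a(\alpha)$ vanish on the six exceptional fibers of $f$. These fibers are simply connected, hence the classes descend uniquely to $H^2(\bD,\ZZ)$. By the Lefschetz theorem this group is $H^2(M,\ZZ)$. We obtain a morphism of Hodge structures $\bar a\colon T\to H^2(M,\ZZ)$. By Propositions~\ref{aj} and~\ref{compact},
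\begin{equation}\label{form}
\int_ML^2\,\bar a(\alpha)\,\bar a(\beta)=-4\,\alpha\cdot\beta.
\end{equation}
So $\bar a$ is injective. Its image consists of primitive classes, since $T$ has no Hodge classes.

The irreducible Hodge structure $T_\QQ$ has dimension 22 and Hodge group $\mathsf{SO}(T)$. It cannot occur in a projective K3 surface or in an abelian variety of dimension at most 4. By the Beauville--Bogomolov decomposition, a finite \'etale cover of $M$ is hyper-K\"ahler. Both varieties have $\chi(\CO)=3$, so $M$ itself is hyper-K\"ahler.

Guan~\cite{Gn} showed that a hyper-K\"ahler fourfold with $b_2>8$ has $b_2=23$, $H^4=S^2H^2$ over $\QQ$, and $c_2^2=828$. Let $q$ be the positive real multiple of the Beauville--Bogomolov form with $\int x^4=3q(x)^2$. The dual class $q^\vee\in H^4$ satisfies $\int q^\vee x^2=25q(x)$ and $\int(q^\vee)^2=575$. The class $c_2(M)$ is a positive multiple of $q^\vee$, so it equals $\frac65q^\vee$. Hence for $x\in H^2(M,\ZZ)$ the number $q(x)=\frac1{30}\int c_2x^2$ is rational, and
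\[
\chi(x)=\tfrac18\,(q(x)+4)(q(x)+6).
\]
As in~\cite{DHMV}, integrality of $\chi(x)$ forces $q(x)$ to be an even integer.

Now~\eqref{form} reads $q(L)\,q(\bar a\alpha,\bar a\beta)=-4\,\alpha\cdot\beta$. The form on $T$ is indivisible, so $q(L)$ is 2 or 4.

Since $M$ and the exceptional fibers of $f$ are simply connected, $H^1(D,\ZZ)=0$ and $H^2(D,\ZZ)$ is torsion free. So $f^*L-H$ is linearly equivalent to an effective divisor. The vertices of conics in $\Gamma\cup\Theta$ span $W$, hence $h^0(D,f^*L)\ge7$. The hypersurface $\bD$ has isolated singularities, so it is normal, and $h^0(D,f^*L)=\chi(L)-1$. For $q(L)=2$ this number would be 5. Therefore
\[
q(L)=4,\qquad q(\bar a\alpha,\bar a\beta)=-\alpha\cdot\beta.
\]

In particular $T$ is even. It is indefinite of rank 22 and its discriminant divides 8, so it contains a hyperbolic plane~\cite[Corollary~1.13.5]{Ni}. The standard basis of this plane gives classes $l,m\in H^2(M,\ZZ)$ with $\int l^4=0$ and $\int l^2m^2=2$. By~\cite[Theorem~1.5]{DHMV}, a hyper-K\"ahler fourfold with such classes is of K3$^{[2]}$-type.

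So $q$ is the Beauville--Bogomolov form itself. A class of square 4 in the K3$^{[2]}$ lattice has divisibility 1, and $L^\perp$ has discriminant 8. By Corollary~\ref{lattice} the finite index inclusion $\bar a(T)\subset L^\perp$ is an equality.

This proves Theorem~\ref{main} for very general $X$. The variety $M$ and the maps $f$ and $g$ are algebraic, so they spread out over an \'etale cover of a dense open set of triples $(\lambda,\mu,\nu)$. After shrinking this set all the assertions persist, which proves the theorem for general $X$.

\begin{corollary}
The vanishing lattice of a K\"uchle fourfold of type {\rm(c5)} is
\[
\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)^{\oplus2}\oplus \mathrm{E}_8^{\oplus2}\oplus\langle2\rangle\oplus\langle4\rangle,
\]
and for very general $X$ we have $\Pic M=\ZZ L$.
\end{corollary}
\begin{proof}
This is the lattice $L^\perp$ with the sign of the form reversed. For very general $X$ it contains no Hodge classes.
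\end{proof}

\end{document}
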